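\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\begin{center}\textbf{#1}\end{center}}

\begin{document}

\title{\bf Small-time global stabilization for a Zakharov-Kuznetsov equation with a Neumann boundary control on the right}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider the Zakharov-Kuznetsov equation, a two-dimensional form of the Korteweg-de Vries equation, on a rectangle. The Dirichlet data are zero and a Neumann control acts on the right side. For every rectangle and every $T>0$, we construct a continuous $T$-periodic state feedback for which the origin is stable and every solution, however large, vanishes after a time at most $2T$. This includes the critical rectangles, on which the linearized system cannot be stabilized. The analogous statement in one dimension is false for every length. The feedback sends pairs of short waves into the domain, and the nonlinear term converts their interference into an internal damping.
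\end{abstract}

\bigskip
\noindent{\bf 2020 Mathematics Subject Classification}. 93D15, 93D40, 35Q53.

\bigskip
\noindent{\bf Key Words}. Zakharov-Kuznetsov equation, global stabilization, finite-time stabilization, critical lengths, oscillating feedback.

\section{Introduction}

Let $L>0$, $B>0$ and $\Omega=(0,L)\times(0,B)$. We study the controlled Zakharov-Kuznetsov (ZK) equation \cite{ZK}
\begin{equation}\label{zk}
\left\{
\begin{array}{ll}
v_t+v_x+v_{xxx}+v_{xyy}+vv_x=0 &\text{in }\Omega,\\[2pt]
v=0 &\text{on }\partial\Omega,\\[2pt]
v_x(t,L,y)=f(t,y) &\text{for }y\in(0,B).
\end{array}\right.
\end{equation}
The state $v(t)$ belongs to $H=L^2(\Omega)$, whose norm is written $|\cdot|$. The control $f(t)$ belongs to $U=L^2(0,B)$. Both are real valued. Our subject is the following question.

\medskip
Problem {\bf (G)}: Given $T>0$, is there a continuous feedback $f(t)=F(t,v(t))$, periodic in time, which makes the origin stable and brings \emph{every} solution of \eqref{zk} to rest within the time $T$?
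\medskip

A positive answer for all $T$ is called small-time global stabilization. It gives exponential decay at any rate, with no restriction on the size of the data.

Solutions are defined in Section \ref{seclin}. The next result is standard (see \cite{Fam} for open-loop controls), and a short proof is given in the appendix.

\begin{theorem}\label{well}
Let $f_0\in L^2(s,s';U)$. Let $F:[s,s']\times H\to U$ be continuous, bounded, and Lipschitz in $v$ uniformly in $t$. For every $v^0\in H$, system \eqref{zk} with $f(t)=f_0(t)+F(t,v(t))$ has exactly one solution $v\in C([s,s'];H)\cap L^2(s,s';H^1_0(\Omega))$ with $v(s)=v^0$. It satisfies
\begin{equation}\label{energy}
|v(t_2)|^2\le |v(t_1)|^2+\int_{t_1}^{t_2}|f(t)|_U^2\,dt,\qquad s\le t_1\le t_2\le s'.
\end{equation}
\end{theorem}

Without the variable $y$, system \eqref{zk} is the Korteweg-de Vries (KdV) system on $(0,L)$ with a Neumann control on the right. Rosier \cite{Ros} proved that its linearization at $0$ is controllable exactly when $L$ is outside
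\[
\cN=\Big\{2\pi\sqrt{(k^2+kl+l^2)/3}\ :\ k,l\ge1\text{ integers}\Big\}.
\]
For $L\notin\cN$, Coron and L\"u \cite{CL} obtained any prescribed decay rate for small solutions by means of a Fredholm transformation. Nguyen \cite{Ng} later obtained local finite-time stabilization for the same lengths. For $L\in\cN\setminus2\pi\Z$, Coron, Rivas and Xiang \cite{CRX} proved local exponential stabilization by a time-periodic feedback.

These results either exclude the critical lengths or give a limited rate there, and all of them require small data. In one dimension there are real obstructions. Small-time local controllability fails at critical lengths \cite{CKN,NX,ZL}. Moreover, Zhuo and Liu \cite[Lemma 3.1]{ZL} found that, for any length and any control, each Dirichlet eigenvalue of $-\partial_x^2-v/6$ stays on the same side of $1/4$. A large positive bump has more eigenvalues below $1/4$ than the zero state. Hence Problem {\bf (G)} has a negative answer for the KdV system at every length.

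The critical lengths are still present in \eqref{zk}. Put $\kappa=\pi/B$. In the linearized equation, the coefficient of $\sin(j\kappa y)$ solves a linear KdV equation with drift $1-j^2\kappa^2$. We call $\Omega$ \emph{critical} if
\begin{equation}\label{crit}
j\kappa<1\quad\text{and}\quad L\sqrt{1-j^2\kappa^2}\in\cN\quad\text{for some integer }j\ge1.
\end{equation}
The linearized system then has an undamped mode on which the control has no effect. Doronin and Larkin \cite{DL} discuss these rectangles and prove the decay of small solutions under restrictions on the size of $\Omega$. Faminskii \cite{Fam} proves decay and boundary controllability for small data. Chen and Rosier \cite{CR} study the linear equation with a Dirichlet control on the left. We know of no earlier boundary feedback that stabilizes \eqref{zk} globally, or that gives exponential decay on a critical rectangle.

Linear methods, including the one of \cite{CL}, cannot act on a critical mode and treat $vv_x$ as a small error. Here this term does the stabilizing. The idea is as follows. The linearized equation has the solutions
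\[
\cos(\tau t+\xi x)\sin(\eta y),\qquad \tau=\xi^3+(\eta^2-1)\xi .
\]
When $\eta$ is large, the boundary control can sustain such a wave in the whole rectangle, up to thin boundary layers. Send two of them, with amplitudes $a$ and $b$, with the same $\tau$, and with wave numbers $(\xi,\eta)$ and $(\xi-\omega,\eta+k\kappa)$. The square of their sum contains the slowly varying term $\frac12ab\cos(\omega x)\cos(k\kappa y)$. The other terms oscillate rapidly or do not depend on $x$. Thus $vv_x$ produces the internal force
\[
\tfrac14\,ab\,\omega\sin(\omega x)\cos(k\kappa y),
\]
which can have either sign. If $b$ depends suitably on the state, finitely many such forces add up to a strong damping. In one dimension a large $\tau$ corresponds to a single real $\xi$, so these pairs of waves do not exist.

Only a bounded range of $\omega$ is available for each $k$, and a damping of rate $\lambda$ requires large amplitudes. We show that they need not exceed $\exp(C\lambda^{2/3})$. This growth is slow enough to use infinitely many rates within one period, and it leads to our main result.

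\begin{theorem}\label{main}
Let $L$, $B$ and $T$ be arbitrary positive numbers. There is a continuous map $F:\R\times H\to U$, $T$-periodic in time, with $F(\cdot,0)=0$ and the following properties.
\begin{itemize}
\item[(i)] For every $s\in\R$ and $v^0\in H$, system \eqref{zk} with $f(t)=F(t,v(t))$ has exactly one solution on $[s,+\infty)$ with $v(s)=v^0$.
\item[(ii)] This solution satisfies $v(t)=0$ for $t\ge s+2T$. If $s\in T\Z$, then $v(t)=0$ for $t\ge s+T$.
\item[(iii)] For every $\gamma\in(0,1/2)$ and $M>0$ there is $C>0$ such that, if $|v^0|\le M$, then $|F(t,v^0)|_U\le C|v^0|^\gamma$ for all $t$, and
\[
\sup_{t\ge s}|v(t)|\le C|v^0|^{\gamma}\ \text{ if }s\in T\Z,\qquad
\sup_{t\ge s}|v(t)|\le C|v^0|^{\gamma^2}\ \text{ for every }s .
\]
\end{itemize}
\end{theorem}

At each time, $F$ is a smooth function of finitely many Fourier coefficients of the current state, with values in a finite-dimensional subspace of $U$. The threshold $1/2$ in (iii) cannot be raised.

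\begin{proposition}\label{sharp}
Let $\Omega$ be critical, and let $\gamma>1/2$, $\lambda>0$ and $C>0$. There are arbitrarily small states $v^0$ for which no control gives $|v(t)|\le Ce^{-\lambda t}|v^0|^\gamma$ for all $t\ge0$.
\end{proposition}

Several ideas in the proof have earlier sources. Producing new forces through a quadratic term is the principle of Agrachev and Sarychev \cite{AS}, who use open-loop internal controls. Oscillations with state-dependent amplitudes were used in finite dimension by Morin, Pomet and Samson \cite{MPS}. Passing from rapid to finite-time stabilization along shrinking time intervals is due to Coron and Nguyen \cite{CN}; see also Xiang \cite{Xi}. Coron and Xiang \cite{CX} obtained small-time global stabilization for the viscous Burgers equation with three scalar controls, one of which acts inside the domain. The new ingredients here are the internal damping generated from the boundary and the bound on its cost.

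\begin{remark}\rm
We do not obtain a stationary feedback. The Dirichlet condition on the sides $y=0$ and $y=B$ is used in Lemma \ref{damp}, and we make no claim for periodic conditions in $y$.
\end{remark}

We proceed in four stages.
\begin{itemize}
\item Section \ref{seclin} gives estimates for the linearized equation, including one for oscillating sources.
\item Section \ref{secfeed} constructs a feedback designed to halve states of a given size.
\item Section \ref{seccontr} proves that it does so.
\item Section \ref{secproof} proves Theorem \ref{main} and Proposition \ref{sharp}.
\end{itemize}

\section{Estimates for the linearized equation}\label{seclin}

Until the end of Section \ref{seccontr}, $C$ and $c$ denote positive constants depending only on $L$ and $B$. Let $V=H^1_0(\Omega)$, with norm $|\nabla\cdot|$ and dual $V'$. We also use the weighted norm
\[
\|w\|^2=\int_\Omega(1+x)|w|^2,\qquad |w|\le\|w\|\le\ell\,|w|,\qquad \ell=\sqrt{1+L}.
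\]
On a time interval $[0,\delta]$ with $\delta\le1$, we write $CH=C([0,\delta];H)$, $L^2V=L^2(0,\delta;V)$ and so on. We put $X=CH\cap L^2V$ and $L^4=L^4((0,\delta)\times\Omega)$. Ladyzhenskaya's inequality gives
\begin{equation}\label{lady}
|w|_{L^4(\Omega)}^2\le C|w|\,|\nabla w|,\qquad |w|_{L^4}^2\le C|w|_{CH}|w|_{L^2V}.
\end{equation}

For an integer $\mu\ge1$, let $\Pi_\mu$ be the orthogonal projection of $H$ onto the span of $\sin(l\pi x/L)\sin(j\kappa y)$, $1\le l,j\le\mu$. Let $\Pi^y_\mu$ be the projection onto the modes $j\le\mu$, with no restriction in $x$. Then
\begin{equation}\label{tail}
|w-\Pi_\mu w|\le C\mu^{-1}|\nabla w|,\qquad w\in V.
\end{equation}

Consider the problem
\begin{equation}\label{lin}
w_t+w_x+\Delta w_x=g,\qquad w|_{\partial\Omega}=0,\qquad w_x(t,L,y)=f,\qquad w(0)=w^0 .
\end{equation}
A solution is a function $w\in X$ with $w(0)=w^0$ such that
\begin{equation}\label{weak}
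\frac{d}{dt}\int_\Omega we=\int_\Omega w\,(e_x+\Delta e_x)+\int_0^Bf\,e_x(L,y)\,dy+\langle g,e\rangle
\end{equation}
whenever $e=\varphi(x)\sin(j\kappa y)$ with $\varphi\in H^3(0,L)$ and $\varphi(0)=\varphi(L)=\varphi'(0)=0$. A solution of \eqref{zk} is a solution of \eqref{lin} with $g=-\frac12\partial_x(w^2)$, which lies in $L^2V'$ by \eqref{lady}. On a longer time interval we require this on every compact subinterval of length at most $1$. The following lemma is proved in the appendix.

\begin{lemma}\label{linear}
For $w^0\in H$, $f\in L^2U$ and $g\in L^2V'$, problem \eqref{lin} has a unique solution $w=\Lambda(w^0,f,g)$. The functions $|w|^2$ and $\|w\|^2$ are absolutely continuous, and
\begin{gather}
\frac{d}{dt}|w|^2\le|f|_U^2+2\langle g,w\rangle,\label{e1}\\
\frac{d}{dt}\|w\|^2+|\nabla w|^2\le|w|^2+\ell^2|f|_U^2+2\langle g,(1+x)w\rangle,\label{e2}\\
|w|_X+\mu^{-3}|\partial_t\Pi_\mu w|_{L^2H}\le C\big(|w^0|+|f|_{L^2U}+|g|_{L^2V'}\big),\qquad\mu\ge1.\label{e3}
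\end{gather}
The equation does not couple different modes $\sin(j\kappa y)$.
\end{lemma}

For $q\in L^2H$ we put
\[
\cK q=\Lambda\big(0,0,-\tfrac12\partial_xq\big).
\]
Thus $|\cK q|_X\le C|q|_{L^2H}$, and $\cK q=0$ if $q$ does not depend on $x$. The next lemma shows that $\cK q$ is small if $q$ oscillates rapidly in $t$ or in $y$.

\begin{lemma}\label{osc}
Let $\nu\ge1$ be an integer. Extend functions by $0$ for $t<0$, and put
\[
Jq(t)=\nu^4\int_{t-\nu^{-4}}^tq(s)\,ds .
\]
If $|q|_{L^\infty H}\le A$ and $|J\Pi^y_\nu q|_{L^2H}\le A/\nu$, then $|\cK q|_{CH}+|\cK q|_{L^4}\le CA\nu^{-1/6}$.
\end{lemma}

{\it Proof.} Let $w=\cK q$. The operator $\cK$ commutes with time delays and with $\Pi_\nu^y$. Hence $J\Pi_\nu w=\Pi_\nu\cK(J\Pi^y_\nu q)$ has norm at most $CA/\nu$ in $L^2H$. By \eqref{tail} and \eqref{e3},
\[
|w-\Pi_\nu w|_{L^2H}\le CA/\nu,\qquad
|\Pi_\nu w-J\Pi_\nu w|_{L^2H}\le\nu^{-4}|\partial_t\Pi_\nu w|_{L^2H}\le CA/\nu .
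\]
Therefore $|w|_{L^2H}\le CA/\nu$. For $t-\sigma\le s\le t$, inequality \eqref{e1} gives
\[
|w(t)|^2\le|w(s)|^2+CA\sigma^{1/2}|w|_{L^2V}\le|w(s)|^2+CA^2\sigma^{1/2}.
\]
Averaging in $s$ yields $|w(t)|^2\le CA^2(\sigma^{-1}\nu^{-2}+\sigma^{1/2})$. The choice $\sigma=\nu^{-4/3}$ gives $|w|_{CH}\le CA\nu^{-1/3}$. The bound in $L^4$ follows from \eqref{lady}. \qed

\section{Construction of the feedback law}\label{secfeed}

Put $\varepsilon_0=1/(50\ell)$. The feedback of Theorem \ref{main} is assembled from the pieces given by the next proposition.

\begin{proposition}\label{key}
There are constants $C_1,C_2,\lambda_0\ge1$, depending only on $L$ and $B$, with the following property. Let
\begin{equation}\label{range}
\lambda\ge\lambda_0,\qquad\delta=C_1/\lambda,\qquad e^{-\lambda}\le R\le\sqrt\lambda/C_1 .
\end{equation}
Then there is a smooth map $F:[0,\delta]\times H\to U$, globally Lipschitz in $v$, such that
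\begin{itemize}
\item[(a)] $F(t,v)=0$ if $|v|\le\varepsilon_0R$, and also if $t$ is close to $0$ or to $\delta$;
\item[(b)] $|F(t,v)|_U\le\exp(C_2\lambda^{2/3})\sqrt R$ for all $t$ and $v$;
\item[(c)] if $v$ solves \eqref{zk} with $f(t)=F(t,v(t))$ and $|v(0)|\le R$, then $|v(\delta)|\le R/2$.
\end{itemize}
\end{proposition}

In this section we define $F$ and check (a) and (b). The constant $C_1$ is fixed in Section \ref{seccontr}. The constant $\lambda_0$ is chosen last, and ``for large $\lambda$'' means for $\lambda\ge\lambda_0$. In particular $\delta\le1$. We put
\[
\Gamma=\exp(\lambda^{2/3}).
\]

\step{Step 1: the damping operator}

\begin{lemma}\label{damp}
There is $c_0>0$, depending only on $L$ and $B$, such that for large $\lambda$ there is a projection $S$ of $L^2(\Omega;\mathbb C)$, orthogonal for $\|\cdot\|$, with the following properties. First,
\begin{equation}\label{coer}
c_0\lambda\|u\|^2\le|\nabla u|^2+\lambda^2\|Su\|^2,\qquad u\in V.
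\end{equation}
Second, for $u\in H$,
\begin{equation}\label{repr}
\re Su=\sum_{i=1}^Ic_i(u)\sin(\omega_ix-\phi_i)\cos(k_i\kappa y).
\end{equation}
Here $I\le\Gamma$, the $k_i$ are integers in $[1,2\lambda]$, $\omega_i\in[\kappa/4,\kappa/2]$, $\phi_i\in\R$, and the $c_i$ are real linear forms with $|c_i(u)|\le\Gamma|u|$.
\end{lemma}

{\it Proof.} Let $n=\lceil\sqrt\lambda\,\rceil$, $m=\lceil\lambda\rceil$, $d=\kappa/(8n)$ and $r(x)=d^{-1}\sin(dx)$. For large $\lambda$ we have $1/2\le r'\le1$ on $[0,L]$. Let $P$ be the orthogonal projection of $L^2((0,L),(1+x)dx;\mathbb C)$ onto
\[
\big\{e^{3\mathrm i\kappa x/8}\,Q(r(x))\ :\ Q\text{ a complex polynomial of degree at most }n\big\}.
\]
Let $D$ be the orthogonal projection of $L^2(0,B)$ onto the span of $\cos(k\kappa y)$, $1\le k\le m$. They act on different variables, and we put $S=PD$.

An $H^1$ function on an interval is approximated in $L^2$ by polynomials of degree $n$ with an error at most $C/n$ times its $H^1$ norm (Jackson's theorem). We apply this to $e^{-3\mathrm i\kappa x/8}u$, in the variable $r$ and for each $y$. This gives
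\begin{equation}\label{jack}
\|u-Pu\|^2\le C\lambda^{-1}|\nabla u|^2 .
\end{equation}
Next, let $g\in H^1_0(0,B)$ and write $g=\sum_{k\ge0}g_k\cos(k\kappa y)$. Then $\sum k^2|g_k|^2\le C|g'|_U^2$. The series converges uniformly and $g(0)=0$, so $g_0=-\sum_{k\ge1}g_k$. Hence
\[
|g_0|^2\le2m\sum_{k=1}^m|g_k|^2+\frac2m\sum_{k>m}k^2|g_k|^2 ,
\]
and therefore $|g|_U^2\le C(m|Dg|_U^2+m^{-1}|g'|_U^2)$. We apply this to $g=(Pu)(x,\cdot)$. Since $P$ commutes with $\partial_y$, we get
\[
\|Pu\|^2\le C\big(\lambda\|Su\|^2+\lambda^{-1}|u_y|^2\big).
\]
Together with \eqref{jack}, this proves \eqref{coer}.

For the second property, write $Su=e^{3\mathrm i\kappa x/8}\sum_{k=1}^mQ_k(r(x))\cos(k\kappa y)$. The polynomials $Q_k$ depend linearly on $u$, and $|Q_k|_{L^2(0,L/2)}\le C|u|$. Expanding in Legendre polynomials shows that their coefficients are at most $C^n|u|$. For $p\le n$, the function $r(x)^p$ is a combination of the $e^{\mathrm ildx}$, $|l|\le n$, whose coefficients have total modulus at most $d^{-p}\le(Cn)^n$. Thus $Su$ is a combination of the functions
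\[
e^{\mathrm i(3\kappa/8+ld)x}\cos(k\kappa y),\qquad |l|\le n,\quad1\le k\le m,
\]
with coefficients at most $\exp(C\sqrt\lambda\log\lambda)|u|\le\Gamma|u|$. The frequencies $3\kappa/8+ld$ lie in $[\kappa/4,\kappa/2]$. Taking real parts gives \eqref{repr} with $I=2m(2n+1)$. \qed

\step{Step 2: the waves}

Let $\nu=\lceil\Gamma^{C_3}\rceil$ and $N=\nu^4$, where the constant $C_3\ge1$ is fixed in Section \ref{seccontr}. For $1\le i\le I$, put
\[
\eta_i=4iN\kappa,\qquad\eta_i'=\eta_i+k_i\kappa .
\]
We claim that, for large $\lambda$, there are $\xi_i\in(0,\eta_i/2)$ and $\tau_i\ge N^2$ such that
\begin{equation}\label{res}
\tau_i=\xi_i^3+(\eta_i^2-1)\xi_i=(\xi_i-\omega_i)^3+(\eta_i'^2-1)(\xi_i-\omega_i).
\end{equation}
We drop the index $i$. The second equality means that $\xi$ is a zero of
\[
G(\xi)=(\eta'^2-\eta^2)\xi-\omega\,(3\xi^2-3\xi\omega+\omega^2+\eta'^2-1).
\]
Clearly $G(0)<0$. Since $\eta'^2-\eta^2\ge2\kappa\eta$ and $\omega\le\kappa/2$,
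\[
G(\eta/2)\ge\kappa\eta^2-\tfrac\kappa2\big(\tfrac34\eta^2+\omega^2+\eta'^2\big)>0,
\]
because $\eta'/\eta$ is close to $1$ and $\eta$ is large. So $G$ has a zero $\xi\in(0,\eta/2)$. As $3\xi^2-3\xi\omega+\omega^2\ge0$, this zero satisfies
\[
\xi\ge\frac{\omega(\eta'^2-1)}{\eta'^2-\eta^2}\ge\frac{cN}{\lambda}.
\]
Hence $\tau\ge(\eta^2-1)\xi\ge N^2$, which proves the claim.

For $\xi\in\R$ and $\eta>1$, put $p=(\frac34\xi^2+\eta^2-1)^{1/2}$ and
\[
Y_{\xi,\eta}(x)=e^{\mathrm i\xi x}-e^{-\mathrm i\xi x/2}\,\frac{\sinh(p(L-x))+e^{3\mathrm i\xi L/2}\sinh(px)}{\sinh(pL)} .
\]
If $\tau=\xi^3+(\eta^2-1)\xi$, the roots of $\sigma^3-(\eta^2-1)\sigma+\mathrm i\tau$ are $\mathrm i\xi$ and $-\mathrm i\xi/2\pm p$. Hence $e^{\mathrm i\tau t}Y_{\xi,\eta}(x)\sin(\eta y)$ solves $w_t+w_x+\Delta w_x=0$. Moreover $Y_{\xi,\eta}(0)=Y_{\xi,\eta}(L)=0$ and, if $pL\ge1$,
\begin{equation}\label{layer}
|Y_{\xi,\eta}(x)-e^{\mathrm i\xi x}|\le e^{-px}+e^{-p(L-x)},\qquad|Y_{\xi,\eta}'(L)|\le C(|\xi|+\eta).
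\end{equation}
By \eqref{res}, the real functions
\begin{align*}
Z_i&=\re\big(e^{\mathrm i\tau_it}\,Y_{\xi_i,\eta_i}(x)\big)\sin(\eta_iy),\\
W_i&=\re\big(e^{\mathrm i(\tau_it+\phi_i)}\,Y_{\xi_i-\omega_i,\eta_i'}(x)\big)\sin(\eta_i'y)
\end{align*}
solve the linearized equation and vanish on $\partial\Omega$. They are bounded by $3$, and for each of them $p\ge cN$.

\step{Step 3: the feedback}

Fix two smooth functions $\chi$ and $\vartheta$ with values in $[0,1]$. We ask that $\chi$ be compactly supported in $(0,3/4)$ and equal to $1$ on $[1/4,1/2]$. We ask that $\vartheta$ vanish outside $(\varepsilon_0,4\ell)$ and equal $1$ on $[2\varepsilon_0,3\ell]$. Let $\Pi=\Pi_{\lceil\lambda^3\rceil}$, and define
\begin{equation}\label{amp}
\begin{gathered}
\theta(t,v)=\chi(t/\delta)\,\vartheta(|\Pi v|/R),\\
a(t,v)=\sqrt R\,\theta(t,v),\qquad
b_i(t,v)=-\frac{4\lambda^2}{\omega_i\sqrt R}\,\theta(t,v)\,c_i(\Pi v).
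\end{gathered}
\end{equation}
The feedback is
\begin{equation}\label{feedback}
F(t,v)(y)=\sum_{i=1}^I\Big(a(t,v)\,\partial_xZ_i(t,L,y)+b_i(t,v)\,\partial_xW_i(t,L,y)\Big).
\end{equation}
It is a smooth, compactly supported function of $(t,\Pi v)$, and it satisfies (a).

From now on, $A\lesssim A'$ means $A\le\Gamma^CA'$, where $C$ does not depend on $\lambda$, $R$, $C_1$ or $C_3$. In particular, $I$, $R$, $1/\delta$ and fixed powers of $\lambda$ are all $\lesssim1$. On the support of $\theta$ we have $|\Pi v|\le4\ell R$, so
\begin{equation}\label{ampb}
|a|+|b_i|\lesssim\sqrt R .
\end{equation}
With \eqref{layer}, this gives $|F|_U\lesssim N\sqrt R$. Property (b) follows once $C_3$ is fixed.

\section{Contraction of the closed-loop system}\label{seccontr}

We now prove part (c) of Proposition \ref{key}. Let $v$ be the solution given by Theorem \ref{well}, with $|v(0)|\le R$ and $f(t)=F(t,v(t))$. We regard $\theta$, $a$ and $b_i$ as functions of $t$ along this solution. By \eqref{e3} they belong to $H^1(0,\delta)$, and they vanish near $t=0$.

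\step{Step 1: decomposition of the solution}

Let $z=\Lambda(0,f,0)$ be the linear response to the control, and let $w=v-z$. Then
\begin{equation}\label{weq}
w=\Lambda(v(0),0,0)+\cK(v^2).
\end{equation}
The function $z$ contains only modes $\sin(j\kappa y)$ with $j\ge N>\lceil\lambda^3\rceil$. Hence
\begin{equation}\label{zhigh}
\Pi v=\Pi w,\qquad|\nabla z|\ge\kappa N|z| .
\end{equation}
We compare $z$ with
\[
\tilde z=\sum_i(aZ_i+b_iW_i)\qquad\text{and}\qquad
\hat z=\sum_i\big(a\cos\alpha_i\sin(\eta_iy)+b_i\cos\alpha_i'\sin(\eta_i'y)\big),
\]
where $\alpha_i=\tau_it+\xi_ix$ and $\alpha_i'=\tau_it+(\xi_i-\omega_i)x+\phi_i$. Thus $\hat z$ is $\tilde z$ without its boundary layers. By \eqref{feedback}, $\tilde z_x(t,L,y)=f$, and so
\begin{equation}\label{ztilde}
\tilde z-z=\Lambda\Big(0,0,\sum_i(\dot aZ_i+\dot b_iW_i)\Big).
\end{equation}

Since $\alpha_i-\alpha_i'=\omega_ix-\phi_i$, we have
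\begin{equation}\label{square}
\hat z^2=\rho+\frac14\sum_i(a^2+b_i^2)+q_{\rm t}+q_{\rm y},
\end{equation}
where
\begin{align*}
\rho&=\frac12\sum_iab_i\cos(\omega_ix-\phi_i)\cos(k_i\kappa y),\\
q_{\rm t}&=\sum_i\Big(\frac{a^2}4\cos2\alpha_i+\frac{b_i^2}4\cos2\alpha_i'+\frac{ab_i}2\cos(\alpha_i+\alpha_i')\cos(k_i\kappa y)\Big).
\end{align*}
The remainder $q_{\rm y}$ is a sum of at most $CI^2$ terms $\beta(t,x)\cos(\eta y)$, with $|\beta|\lesssim R$ and $\eta\ge\kappa N$. Indeed, each such $\eta$ is either a sum of two transverse wave numbers or a difference of two with distinct indices $i$.

The amplitudes \eqref{amp} were chosen so that, by \eqref{repr},
\begin{equation}\label{force}
-\tfrac12\partial_x\rho=-\theta^2\lambda^2\re S\Pi v .
\end{equation}
Finally we put
\[
\zeta=\cK(z^2+2zw-\rho),\qquad u=w-\zeta ,
\]
so that $v=z+\zeta+u$. By \eqref{weq}, \eqref{zhigh} and \eqref{force},
\begin{equation}\label{ueq}
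u=\Lambda\Big(v(0),\,0,\,-\theta^2\lambda^2\re S\Pi(u+\zeta)-\tfrac12\partial_x(u+\zeta)^2\Big).
\end{equation}
Apart from the error $\zeta$, this is the ZK equation with an internal damping.

We use a continuity argument. Let $t_*\in(0,\delta]$ be such that, on $[0,t_*]$,
\begin{equation}\label{boot}
|u|_{CH}+|u|_{L^2V}\le4\ell R,\qquad|\zeta|_{CH}+|\zeta|_{L^4}\le R\lambda^{-3},\qquad|z-\tilde z|_X\le\sqrt R .
\end{equation}
This holds for small $t_*$, and the three quantities are continuous in $t_*$. In Steps 2 and 3 all norms are taken on $[0,t_*]$. We show there that the three inequalities are strict, so that \eqref{boot} holds with $t_*=\delta$.

\step{Step 2: estimate of the errors}

By \eqref{ampb}, \eqref{boot}, \eqref{lady} and $R\lesssim\sqrt R$, we have
\[
|z|_{L^4}+|\hat z|_{L^\infty}+|v|_{L^4}\lesssim\sqrt R .
\]
Then \eqref{weq} and \eqref{e3} give
\begin{equation}\label{wb}
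|w|_X+|\partial_t\Pi w|_{L^2H}\lesssim R .
\end{equation}
We differentiate \eqref{amp} and use $\Pi v=\Pi w$ to obtain
\begin{equation}\label{adot}
|\dot a|_{L^2(0,t_*)}+|\dot b_i|_{L^2(0,t_*)}\lesssim\sqrt R .
\end{equation}
Each $Z_i$ and $W_i$ is the $y$-derivative of a function bounded by $C/N$, so its norm in $V'$ is at most $C/N$. Hence \eqref{ztilde} and \eqref{e3} yield
\begin{equation}\label{zerr}
|z-\tilde z|_X\lesssim\sqrt R/N .
\end{equation}
By \eqref{layer}, $|\tilde z-\hat z|_{L^4}\lesssim\sqrt R\,N^{-1/4}$. Therefore $|z-\hat z|_{L^4}\lesssim\sqrt R/\nu$.

The second term on the right of \eqref{square} does not depend on $x$. Thus $\zeta=\cK q_1+\cK q_2$, with
\[
q_1=(z-\hat z)(z+\hat z+2w),\qquad q_2=q_{\rm t}+q_{\rm y}+2\hat zw .
\]
By H\"older's inequality, $|q_1|_{L^2H}\lesssim R/\nu$, and so $|\cK q_1|_X\lesssim R/\nu$.

We apply Lemma \ref{osc} to $q_2$. By \eqref{ampb} and \eqref{wb}, $|q_2|_{L^\infty H}\lesssim R$. Each term of $q_{\rm t}$ oscillates at the time frequency $2\tau_i\ge N^2$. Its amplitude vanishes at $t=0$ and, by \eqref{ampb} and \eqref{adot}, has total variation $\lesssim R$. An integration by parts in $t$ gives
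\[
|Jq_{\rm t}|_{L^2H}\lesssim R\nu^4N^{-2}\le R/\nu .
\]
Each term of $q_{\rm y}+2\hat zw$ has the form $\beta\cos(\eta y)$ or $\beta\sin(\eta y)$, where $\eta\ge\kappa N$ and, by \eqref{wb}, $|\beta|_{L^2H}+|\beta_y|_{L^2H}\lesssim R$. We integrate it against $\sin(j\kappa y)$ with $j\le\nu$. An integration by parts in $y$ produces no boundary term and gains a factor $C\nu/N$. Summing the squares over $j\le\nu$, we get
\[
|\Pi^y_\nu(q_{\rm y}+2\hat zw)|_{L^2H}\lesssim R\nu^{3/2}N^{-1}\le R/\nu .
\]
The operators $J$ and $\Pi^y_\nu$ are commuting contractions of $L^2H$. Hence Lemma \ref{osc} applies with some $A\lesssim R$, and
\begin{equation}\label{zetaerr}
|\zeta|_{CH}+|\zeta|_{L^4}\lesssim R\nu^{-1/6}.
\end{equation}
The powers of $\Gamma$ implicit in \eqref{zerr} and \eqref{zetaerr} do not depend on $C_3$. We fix $C_3$ so large that these two estimates make the last two inequalities of \eqref{boot} strict.

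\step{Step 3: the energy estimate}

We apply \eqref{e2} to \eqref{ueq}. Write $(\cdot,\cdot)$ for the scalar product associated with $\|\cdot\|$. Since $u$ is real and $S$ is an orthogonal projection, $(\re Su,u)=\|Su\|^2$. By \eqref{tail}, $|u-\Pi u|\le C\lambda^{-3}|\nabla u|$. Hence
\[
-2\theta^2\lambda^2\big(\re S\Pi(u+\zeta),u\big)\le-2\theta^2\lambda^2\|Su\|^2+C\big(\lambda^{-1}|\nabla u|+\lambda^2|\zeta|\big)|u| .
\]
Let $|\cdot|_4$ denote the norm of $L^4(\Omega)$. The nonlinear term contributes
\begin{align*}
\int_\Omega(u+\zeta)^2\,\partial_x\big((1+x)u\big)
&=\frac23\int_\Omega u^3+\int_\Omega(2u\zeta+\zeta^2)\,\partial_x\big((1+x)u\big)\\
&\le C\big(|u|^2+|u|_4|\zeta|_4+|\zeta|_4^2\big)|\nabla u| .
\end{align*}
Put $E=|\nabla u|^2+\theta^2\lambda^2\|Su\|^2$. Young's inequality gives
\[
\frac{d}{dt}\|u\|^2+\frac12E\le C\big(|u|^2+|u|^4+\lambda^4|\zeta|^2+|u|_4^2|\zeta|_4^2+|\zeta|_4^4\big).
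\]
By \eqref{boot}, \eqref{lady} and \eqref{range}, the integral of the right side over $[0,t_*]$ is at most
\[
CR^2\big(\delta+\delta R^2+R^2\lambda^{-6}\big)\le CR^2\Big(\frac{C_1}\lambda+\frac1{C_1}+\frac1{\lambda^5}\Big).
\]
We fix $C_1\ge1200\,\ell^2/c_0$ so large that this is at most $R^2/100$ for large $\lambda$. Then
\begin{equation}\label{almost}
\|u(t)\|^2+\frac12\int_s^tE\le\|u(s)\|^2+\frac{R^2}{100},\qquad0\le s\le t\le t_* .
\end{equation}
Taking $s=0$, we obtain
\begin{equation}\label{ub}
|u|_{CH}^2\le2\ell^2R^2,\qquad\int_0^{t_*}E\le3\ell^2R^2 .
\end{equation}
So the first inequality of \eqref{boot} is strict as well. It follows that \eqref{boot}, \eqref{almost} and \eqref{ub} hold with $t_*=\delta$.

\step{Step 4: conclusion}

Let $t\in[\delta/4,\delta/2]$, so that $\chi(t/\delta)=1$. We have $|\Pi v|\le|u|+|\zeta|\le3\ell R$. If $|\Pi v|\ge2\varepsilon_0R$, then $\theta=1$, and \eqref{coer} gives $\|u\|^2\le E/(c_0\lambda)$. Otherwise, for large $\lambda$,
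\[
|u|\le|\Pi v|+|\zeta|+|u-\Pi u|\le3\varepsilon_0R+C\lambda^{-3}|\nabla u| .
\]
In both cases
\[
\|u\|^2\le\frac E{c_0\lambda}+18\ell^2\varepsilon_0^2R^2\le\frac E{c_0\lambda}+\frac{R^2}{100}.
\]
We average over $[\delta/4,\delta/2]$ and use \eqref{ub}. There is a time $s$ in this interval with
\[
\|u(s)\|^2\le\frac{12\ell^2R^2}{c_0C_1}+\frac{R^2}{100}\le\frac{2R^2}{100}.
\]
Then \eqref{almost} gives $|u(\delta)|\le R/5$.

It remains to see that the waves have left the domain. On $[3\delta/4,\delta]$ both $f$ and $\tilde z$ vanish. In particular, $|z(3\delta/4)|\le\sqrt R$ by \eqref{boot}. On this interval, \eqref{e2} and \eqref{zhigh} give $\frac d{dt}\|z\|^2\le-cN^2\|z\|^2$. Since $N^2\delta\ge\Gamma$ and $R\ge e^{-\lambda}$, for large $\lambda$ we get
\[
|z(\delta)|\le\ell\sqrt R\,e^{-c\Gamma}\le\ell R\,e^{\lambda/2-c\Gamma}\le R/10 .
\]
Altogether, $|v(\delta)|\le R/5+R\lambda^{-3}+R/10\le R/2$. This proves Proposition \ref{key}. \qed

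\section{Proof of Theorem \ref{main}}\label{secproof}

{\it Proof of Theorem \ref{main}.} Let $\lambda_*\ge\max(\lambda_0,C_1^2)$. For $j\in\Z$, put
\[
R_j=2^{-j},\qquad
\lambda^{(j)}=\begin{cases}\lambda_*4^{-j}&\text{if }j\le0,\\ \lambda_*(1+j)^{5/4}&\text{if }j\ge0,\end{cases}
\qquad\delta_j=\frac{C_1}{\lambda^{(j)}} .
\]
Each pair $(\lambda^{(j)},R_j)$ satisfies \eqref{range}. Let $F_j$ be the corresponding feedback from Proposition \ref{key}. The series $T'=\sum_j\delta_j$ converges, and we choose $\lambda_*$ so large that $T'<T$.

Put $t_j=\sum_{i<j}\delta_i$. The intervals $[t_j,t_{j+1}]$ fill $(0,T')$. Those designed for large states accumulate at $0$, and those designed for small states accumulate at $T'$. Define
\[
F(t,v)=\begin{cases}F_j(t-t_j,v)&\text{if }t\in[t_j,t_{j+1}],\\0&\text{if }t=0\text{ or }t\in[T',T],\end{cases}
\]
and extend $F$ by periodicity.

For $j\ge0$, property (b) gives
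\[
|F_j|_U\le\exp\big(C_2\lambda_*^{2/3}(1+j)^{5/6}\big)\,2^{-j/2}.
\]
Hence, for every $\gamma\in(0,1/2)$ and every $j_0\in\Z$, there is a constant $C$ such that
\begin{equation}\label{Fj}
\sup_{t,v}|F_j(t,v)|_U\le CR_j^\gamma,\qquad j\ge j_0 .
\end{equation}
This shows that $F$ is continuous at $t=T'$. By (a), $F$ is continuous at each $t_j$. On a bounded subset of $H$, again by (a), $F$ vanishes for $t$ near $0$. So $F$ is continuous on $\R\times H$.

Since $F_j(t,v)\ne0$ implies $R_j<|v|/\varepsilon_0$, estimate \eqref{Fj} also gives the bound on $F$ in (iii).

\medskip
{\it Proof of (i).} It suffices to solve on $[s,T]$ for $s\in[0,T)$. If $s=0$, any solution is bounded near $t=0$, so its control vanishes there. Conversely, the solution with $f=0$ is bounded by \eqref{energy}, so it solves the closed-loop system near $t=0$. We may therefore assume $s>0$.

Theorem \ref{well} gives a unique solution on $[T',T]$ and on each of the successive intervals $[t_j,t_{j+1}]$. If $s<T'$, the resulting control is bounded on $[s,T')$ by \eqref{Fj}. The solution thus coincides on $[s,T')$ with the open-loop solution for this control, which is defined and continuous on $[s,T']$. This proves existence and uniqueness.

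\medskip
{\it Proof of (ii).} Let $s=0$, and choose $j_0$ with $\varepsilon_0R_{j_0}\ge|v^0|$. By \eqref{energy} and (a), the control vanishes on $[0,t_{j_0}]$, and $|v(t_{j_0})|\le|v^0|\le R_{j_0}$. By (c) and induction, $|v(t_j)|\le R_j$ for all $j\ge j_0$. Hence $v(T')=0$, and $v$ remains zero by uniqueness. For general $s$, we apply this from the first multiple of $T$ after $s$.

\medskip
{\it Proof of (iii).} Let $s\in[0,T)$ and $0<|v^0|\le M$. Let $j$ be the least integer with $\varepsilon_0R_j<|v^0|$. It is bounded below in terms of $M$. As in the proof of (ii), the control vanishes before the time $t_j$. By \eqref{energy} and \eqref{Fj}, for $t\in[s,T]$,
\[
|v(t)|^2\le|v^0|^2+C\sum_{i\ge j}\delta_iR_i^{2\gamma}\le C|v^0|^{2\gamma},
\]
where $C$ now depends also on $T$, $\gamma$ and $M$. If $s=0$, this and (ii) give the first bound. If $s>0$, we apply the same estimate once more on $[T,2T]$ and obtain the second. \qed

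{\it Proof of Proposition \ref{sharp}.} Let $j$ be as in \eqref{crit}. By \cite[Lemma 3.5]{Ros} and a change of scale, there are $\sigma\in\mathbb C$ and a nonzero $\varphi\in H^3(0,L;\mathbb C)$ with
\[
\varphi'''+(1-j^2\kappa^2)\varphi'=\sigma\varphi,\qquad\varphi(0)=\varphi(L)=\varphi'(0)=\varphi'(L)=0 .
\]
Multiplying by $\bar\varphi$ and integrating shows that $\re\sigma=0$. We may assume that $\re\varphi\ne0$.

Let $e=\varphi(x)\sin(j\kappa y)$. For any control, \eqref{weak} gives
\[
\frac d{dt}\int_\Omega ve=\sigma\int_\Omega ve+\frac12\int_\Omega v^2e_x .
\]
If $v(t)\to0$ in $H$, it follows that
\[
\Big|\int_\Omega v^0e\Big|\le\frac12|e_x|_{L^\infty(\Omega)}\int_0^\infty|v(t)|^2\,dt .
\]
Take $v^0=\varepsilon\re e$. The left side is at least $\varepsilon|\re e|^2$. If the stated decay held, the right side would be $O(\varepsilon^{2\gamma})$. Since $2\gamma>1$, this is impossible for small $\varepsilon>0$. \qed

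\appendix
\section{Appendix}

{\it Proof of Lemma \ref{linear}.} The coefficient of $\sin(j\kappa y)$ in \eqref{lin} solves
\[
w_t+(1-j^2\kappa^2)w_x+w_{xxx}=g,\qquad w(t,0)=w(t,L)=0,\qquad w_x(t,L)=f .
\]
Consider the operator $-\partial_x^3-(1-j^2\kappa^2)\partial_x$ with domain $\{w\in H^3(0,L):w(0)=w(L)=w'(L)=0\}$. As in \cite[Proposition 3.1]{Ros}, it is closed, and both it and its adjoint are dissipative. It therefore generates a contraction semigroup. The functions $\varphi$ in \eqref{weak} form the domain of the adjoint. Uniqueness follows from the uniqueness of weak solutions for such semigroups.

Suppose first that the data contain finitely many modes, with smooth and compactly supported coefficients. After lifting $f$, each coefficient of the solution lies in $C^1L^2\cap CH^3$. Put $h=w_x(t,0,\cdot)$. Integration by parts gives
\begin{gather*}
\frac d{dt}|w|^2+|h|_U^2=|f|_U^2+2\langle g,w\rangle,\\
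\frac d{dt}\|w\|^2+3|w_x|^2+|w_y|^2+|h|_U^2=|w|^2+\ell^2|f|_U^2+2\langle g,(1+x)w\rangle .
\end{gather*}
By Gronwall's lemma, $|w|_X+|h|_{L^2U}$ is bounded by the right side of \eqref{e3}.

For $e$ in the range of $\Pi_\mu$, identity \eqref{weak} holds with the additional term $-\int_0^Bh\,e_x(0,y)\,dy$ on the right. For such $e$,
\[
|e_x+\Delta e_x|+|\nabla e|+|e_x(0,\cdot)|_U+|e_x(L,\cdot)|_U\le C\mu^3|e| .
\]
This gives the bound on $\partial_t\Pi_\mu w$. The general case follows by density, the two identities being taken in integrated form. \qed

{\it Proof of Theorem \ref{well}.} We may assume that $[s,s']=[0,\delta]$ with $\delta\le1$. Let $v_1=\Lambda(v^0,f_0,0)$. Solutions are the fixed points of
\[
\Phi(v)=v_1+\Lambda(0,F(\cdot,v),0)+\cK(v^2).
\]
On $[0,\sigma]$, by \eqref{e3} and \eqref{lady}, and with constants depending also on $F$,
\begin{gather*}
|\Phi(v)-v_1|_X\le C\big(\sqrt\sigma+|v|_{L^4}^2\big),\\
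|\Phi(v)-\Phi(\tilde v)|_X\le C\big(\sqrt\sigma+|v|_{L^4}+|\tilde v|_{L^4}\big)|v-\tilde v|_X .
\end{gather*}
Since $|v_1|_{L^4}\to0$ as $\sigma\to0$, the map $\Phi$ is a contraction of a small ball of $X$ centered at $v_1$ when $\sigma$ is small. The second inequality, used on successive short intervals, gives uniqueness.

For $v\in V$ we have $\langle\partial_x(v^2),v\rangle=0$, so \eqref{e1} gives \eqref{energy}. In \eqref{e2} the nonlinear term contributes $\frac23\int_\Omega v^3\le C|v|^2|\nabla v|$. Hence $v$ is bounded in $L^2V$, and therefore in $L^4$, on its maximal interval of existence. The formula $v=\Phi(v)$ then shows that $v$ is continuous in $H$ up to the end of this interval. Consequently the solution exists on $[0,\delta]$. \qed

\end{document}
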